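\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{Energy Loss without Shocks in a Surface Wave Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the periodic Burgers equation with the dispersive term $\Lambda^\al Hu$ and ask whether a solution without shocks can lose energy. For $0\le\al<2/3$ we prove that every continuous weak solution conserves the $L^2$ norm. For $2/3<\al<2$, $\al\neq1$, we construct from every smooth initial datum infinitely many H\"older continuous solutions which do not conserve it. For $3/2\le\al<2$ we obtain a sharp theorem of Onsager type: the critical H\"older exponent is $(\sqrt2-\sqrt\al)^2$. For $\al\ge2$ every H\"older continuous solution conserves the norm.
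\end{abstract}

\section{Introduction.}

This paper concerns the energy $E(t)=\int_\T u(x,t)^2dx$ of the weak solutions of
\begin{equation}\label{eq}
u_t+uu_x=\Lambda^\al Hu,\qquad x\in\T=\R/2\pi\mathbb{Z},\quad \al\ge0,
\end{equation}
where the Hilbert transform $H$ and the operator $\Lambda^\al$ have symbols $-i\sign(k)$ and $|k|^\al$. We write the equation as $u_t+uu_x+Lu=0$, with
$$\widehat{Lf}(k)=i\omega(k)\hat f(k),\qquad \omega(k)=k|k|^{a},\qquad a=\al-1 .$$
By a \emph{continuous solution} we mean a real continuous function on $\T\times[0,T]$ which solves (\ref{eq}) in the sense of distributions. It is \emph{of class $C^\theta$} if $\sup_t\|u(\cdot,t)\|_{C^\theta(\T)}<\infty$.

The case $\al=0$ is a model for the boundary of a vortex patch (see \cite{MW} and \cite{BH}). The value $\al=1/2$ gives the dispersion of deep water waves, and $\al=2,3$ give the Benjamin--Ono and Korteweg--de Vries equations. A. Castro, D. C\'ordoba and F. Gancedo \cite{CCG} proved on the line that smooth solutions can blow up when $0\le\al<1$. Solutions that break like those of the Burgers equation were later obtained in \cite{HT}, \cite{SW}, \cite{Ya} and \cite{OP}. In particular, S.-J. Oh and F. Pasqualotto \cite{OP} showed that the cube root singularity of the Burgers equation persists, and is stable, for $\al<2/3$. Entropy solutions for $\al=0$ were constructed in \cite{BN}.

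For the Burgers equation a continuous solution does not dissipate, even in the presence of a bounded source (see \cite{Da} and \cite{ABC}). The incompressible Euler equations behave differently. As L. Onsager \cite{On} predicted, their $C^\theta$ solutions conserve energy if $\theta>1/3$ \cite{CET} and may fail to do so if $\theta<1/3$ \cite{Is}. We show that (\ref{eq}) passes from the first behavior to the second at $\al=2/3$. More precisely, our three theorems imply the following:

\begin{quote}
\emph{Let $\al\ge0$, $\al\ne2/3$. Equation (\ref{eq}) has a H\"older continuous solution with nonconstant energy if and only if $2/3<\al<2$ and $\al\neq1$.}
\end{quote}

In section \ref{s2} we prove conservation for $\al<2/3$. Following the idea of \cite{CCG}, we convolve $u$ with an odd kernel and obtain a Riccati inequality along trajectories. Used at every scale, it forces a continuous solution to have any H\"older exponent below $1-\al$. One-sided H\"older bounds for entropy solutions, with weaker dispersion, appear in \cite{MX}.

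In section \ref{s3} we construct nonconservative solutions of class $C^\theta$ for every $\theta<\theta_\al$, where
\begin{equation}\label{theta}
\theta_\al=\begin{cases}(\sqrt{2\al}-\sqrt{2\al-1})^2&\text{if } 2/3<\al<1,\\ (\sqrt2-\sqrt\al)^2&\text{if } 1<\al<2.\end{cases}
\end{equation}
The method is convex integration \cite{DS}, with the gluing in time of \cite{Is} and \cite{BDSV} carried out for the linearized equation (compare \cite{GR}). The building blocks are periodic traveling waves of (\ref{eq}) itself, modulated in the manner of Whitham \cite{Wh}. A wave of amplitude $\de^{1/2}$ and frequency $\la$ cancels an error of size $\de$ and frequency $\mu\ll\la$, and it leaves an error of size about
$$\de^{1/2}\,\frac{\mu}{\la}\,\max(\mu^a,\la^a).$$
Its amplitude has to be small compared with its speed $\la^a$. Iterating under this constraint leads to the range $2/3<\al<2$. Nonuniqueness for one-dimensional dispersive equations was shown by M. Christ \cite{Ch}, and convex integration was recently applied to KdV equations in \cite{Pa} and \cite{GMPR}. The solutions in those works are so rough that the nonlinear term needs a generalized definition.

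In section \ref{s4} we prove that $\theta_\al$ is optimal for $3/2\le\al<2$, and that any positive exponent gives conservation for $\al\ge2$. We use normal forms, as in \cite{CKSTT}, \cite{BIT} and \cite{MV}, inside a bootstrap argument for the local energy flux. Known results on unconditional uniqueness also imply conservation, but at the level of $L^2$ they need more dispersion: L. Molinet and W. Zhu \cite{MZ} reach $\al>93/38$ on the line.

Some questions remain open. We do not treat $\al=2/3$ or the endpoint $\theta=\theta_\al$. For $2/3<\al<3/2$, $\al\ne1$, we only place the critical exponent in $[\theta_\al,1/3]$. We do not claim that the energy of our solutions is monotone.

Throughout, $\|\cdot\|$ is the supremum norm. We fix an even function $\rho\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$ and set $\varphi(k)=\rho(k)-\rho(2k)$. For dyadic $N\ge1$, $P_N$ is the multiplier with symbol $\varphi(k/N)$. The mean of a solution is constant and can be removed by a Galilean transformation, which changes $E$ by a constant. In sections \ref{s2} and \ref{s4} we therefore assume that the mean is zero.

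\section{Conservation of energy for $0\le\al<2/3$.}\label{s2}

In this section we show that, when the dispersion is weak, energy cannot be lost without a discontinuity.

\begin{thm}\label{t1}
Let $0\le\al<2/3$ or $\al=1$. Then every continuous solution of (\ref{eq}) has constant energy.
\end{thm}

Proof: The first step is a gain of regularity.

\begin{lemma}\label{reg}
Let $0\le\al<1$, let $u$ be a continuous solution and let $\gamma<1-\al$. Then $\|P_Nu\|\lesssim N^{-\gamma}$ on every compact subinterval of $(0,T)$.
\end{lemma}

Proof of lemma \ref{reg}: The bound holds for $\gamma=0$. Assume that it holds on an interval $I$ for some $\gamma\in[0,1-\al)$. For $0<\ell\le1$ put
$$W(x)=\ell^{-1}e^{-|x|/\ell},\qquad J(x,t)=\int_\R\sign(x-y)W(x-y)u(y,t)\,dy .$$
The map $u\mapsto J$ has symbol $-2i\ell k/(1+\ell^2k^2)$. Hence $LJ$ is continuous on $\T\times I$, and
$$\|LJ\|\lesssim\sum_NN^{\al-\gamma}\min\big(\ell N,(\ell N)^{-1}\big),\qquad\text{so that}\qquad\|LJ\|\le B:=C\ell^{\gamma-\al}.$$
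The formulas
$$J_x=\frac1\ell\int_\R W(x-y)(u(x)-u(y))dy,\qquad J_t=-\frac1{2\ell}\int_\R W(x-y)(u(x)^2-u(y)^2)dy-LJ$$
show that $J$ is $C^1$. The kernel of $J$ is odd and $\int W=2$, so $J^2\le2\int W(x-y)(u(x)-u(y))^2dy$. Therefore
$$J_t+uJ_x=\frac1{2\ell}\int_\R W(x-y)(u(x)-u(y))^2dy-LJ\ge\frac{J^2}{4\ell}-B .$$

Let $t_0\in I$ be at distance $d>0$ from the ends of $I$. By Peano's theorem a trajectory $\dot x=u(x,t)$ passes through any point $(x_0,t_0)$. Suppose that $J_0=J(x_0,t_0)$ satisfies $J_0^2>8\ell B$. Then $\dot J\ge J^2/(8\ell)$ along the trajectory, for $t\ge t_0$ if $J_0>0$ and for $t\le t_0$ if $J_0<0$. Such a function becomes infinite within a time $8\ell/|J_0|$, while $J$ is bounded on $I$. Consequently
$$|J_0|\le(8\ell B)^{1/2}+8\ell/d .$$
Taking $\ell=1/N$ we find $\|P_Nu\|\lesssim\|J\|\lesssim N^{-(1-\al+\gamma)/2}$ on compact subintervals of the interior of $I$. The iterates of $\gamma\mapsto(1-\al+\gamma)/2$ increase to $1-\al$, and the lemma follows. \eop

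If $\al=1$, then $Lu=u_x$ disappears in a moving frame and the same argument applies with $B=0$. Thus, in all the cases of the theorem, $\|P_Nu\|\lesssim N^{-\theta}$ locally in $(0,T)$ for some $\theta\in(1/3,1)$. We finish with the flux estimate of \cite{CET} and \cite{CCFS}, in a notation that will be needed again in section \ref{s4}.

For a function $s$ on the hyperplane $k_1+\dots+k_n=0$ of $\R^n$, and $\chi\in C_c^\infty(0,T)$, let
$$[s;f_1,\dots,f_n]=\int_0^T\sum_{k_1+\dots+k_n=0}s(k)\prod_j\hat f_j(k_j,t)\,dt,\qquad [s]_\chi=[s;\chi u,u,\dots,u].$$
We call $s$ a \emph{symbol of size $M$}, in linear coordinates $\xi_1,\dots,\xi_{n-1}$ with scales $K_1,\dots,K_{n-1}$, if it is supported where $|\xi_j|\lesssim K_j$ and $|\pa_\xi^{l}s|\lesssim M\prod K_j^{-l_j}$ for all multi-indices $l$. By Fourier inversion such a symbol is a superposition of exponentials $e^{iy\cdot k}$ of total mass $\lesssim M$. Each exponential only translates the functions $f_j$, so
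\begin{equation}\label{mult}
|[s;f_1,\dots,f_n]|\lesssim M\prod_j\|f_j\| .
\end{equation}
If $|k_j|\sim N$ on the support of $s$, we may first replace $f_j$ by $\tilde P_Nf_j=\sum_{N'\sim N}P_{N'}f_j$.

For $E_N=\sum_k\rho(k/N)|\hat u(k)|^2$ the equation gives
\begin{equation}\label{flux}
-\int_0^T\chi'E_N\,dt=\frac i3[s_N]_\chi,\qquad s_N=\sum_{j=1}^3k_j\rho(k_j/N).
\end{equation}
We split $s_N$ into the pieces $s_N\prod_j\varphi(k_j/N_j)$. A piece, or a triple of frequencies, is \emph{of type $(m,\la)$} if its smallest frequency has size $m$ and the other two have size $\la$. The pieces of $s_N$ vanish unless $m\lesssim N\lesssim\la$. Since $k\rho(k/N)$ is odd, the mean value theorem shows that each piece is a symbol of size $m$. The coordinates are the smallest frequency and one of the others, with scales $m$ and $\la$. Hence (\ref{flux}) is bounded by a multiple of
$$\sum_{m\lesssim N\lesssim\la}m^{1-\theta}\la^{-2\theta}\lesssim N^{1-3\theta}.$$
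Letting $N\to\infty$ we obtain $E'=0$ in $(0,T)$, and $E$ is continuous on $[0,T]$. \eop

\section{Failure of conservation for $2/3<\al<2$.}\label{s3}

Here we show that for stronger dispersion every smooth solution can be perturbed into a nonconservative one.

\begin{thm}\label{t2}
Let $2/3<\al<2$, $\al\ne1$, and $0<\theta<\theta_\al$. Let $u^*$ be a smooth solution of (\ref{eq}) on $[0,T]$, let $I\subset(0,T)$ be a nonempty open interval and let $\ep_0>0$. Then there is a solution $u\in C([0,T],C^\theta(\T))$ whose energy is not constant and such that
$$u=u^*\quad\text{for } t\notin I,\qquad \sup_t\|u-u^*\|_{C^\theta}\le\ep_0 .$$
\end{thm}

Proof: We obtain $u$ as a limit of smooth solutions of
\begin{equation}\label{rel}
u_t+uu_x+Lu=R_x .
\end{equation}
A function of $t$ can be subtracted from $R$ freely. Moreover, if $(u,R)$ solves (\ref{rel}) and $f$ is periodic, then $u+f_x$ solves (\ref{rel}) with the error
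\begin{equation}\label{new}
R+f_t+uf_x+Lf+\tfrac12f_x^2 .
\end{equation}

We first choose $\be\in(\theta,\theta_\al)$ and $b>1$ such that, with $\gamma=\max(a,ab)$,
\begin{equation}\label{par}
2\be b^2-(1+\be)b+1+\gamma<0,\qquad \be+a>0,\qquad 2\be b+\gamma-\be b^2>0 .
\end{equation}
Take $b=(1+\be)/(4\be)$ if $a<0$, and $b=(1-a+\be)/(4\be)$ if $a>0$. The first condition becomes $(1+\be)^2>8\al\be$ and $(1-a+\be)^2>8\be$ respectively. It holds for $\be<\theta_\al$, with equality at $\be=\theta_\al$. At that value $a=\be(2b^2-4b+1)$ in both cases. Also $b>1$ if $a<0$, because $\theta_\al<1/3$, and $b=(2\theta_\al)^{-1/2}>3/2$ if $a>0$. The second expression in (\ref{par}) then equals $2\be(b-1)^2$. The third equals $\be(b-1)^2$ if $a<0$ and $\be b(b-1)(2b-3)$ if $a>0$. These numbers are positive, so (\ref{par}) holds for $\be$ slightly smaller than $\theta_\al$.

Given a large number $\mu$, we set
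$$\la=\mu^b,\qquad\de=\la^{-2\be},\qquad v=\max(\mu^a,\la^a),\qquad\tau=\frac{\mu^{-\ep}}{\mu v},\qquad n=\lceil\la^{1-\ep}\rceil .$$
By (\ref{par}) we can fix $\ep>0$ so small that $b(1-\ep)>1$ and, as $\mu\to\infty$,
\begin{equation}\label{small}
\frac{\de^{1/2}}{n\tau}+\frac{\de^2}{v^2}=o(\de^b),\qquad n^{-a}\de^{1/2}=o(1).
\end{equation}
We shall also use that $n^a\le v$, that $\de^{1/2}\le\mu^{-\be}\le v$ and that $\tau\mu^\al\le\mu^{-\ep}$.

We say that a pair of smooth functions $(U,R)$ is \emph{of level $\mu$} if $(u^*+U,R)$ solves (\ref{rel}), each $U(\cdot,t)$ is a trigonometric polynomial with zero mean and degree at most $\mu$, and
$$\|U_x\|\le\mu^{1-\be},\qquad\|R\|\le\mu^{-2\be b}.$$

\begin{lemma}\label{step}
Let $\mu$ be large enough, depending on $u^*$ and the parameters. Let $(U,R)$ be of level $\mu$ and vanish outside a time interval whose $3\tau$-neighborhood lies in $(0,T)$. Then there is a pair $(U+G_x,R')$ of level $\la$, which vanishes outside that neighborhood, with
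$$\|G\|\lesssim\tau\de,\qquad\|G_x\|\lesssim\de^{1/2}.$$
\end{lemma}

Proof of lemma \ref{step}: We write $f=O_\mu(A)$ if $\|\pa_x^jf\|\le C_jA\mu^j$ for all $j\ge0$, with constants independent of $\mu$, $U$ and $R$. Let $u=u^*+U$ and $D=\pa_t+u\pa_x$. The Fourier coefficients of $R$ with $|k|>2\mu$ are those of $u^*U$, and they involve only the modes of $u^*$ above $\mu$. Bernstein's inequality thus gives
$$u_x=O_\mu(\mu v),\qquad R=O_\mu(\de).$$
We need two elementary facts. If $f=O_\mu(A)$, then $Lf=O_\mu(\mu^\al A)$, by a dyadic decomposition. If $Df=O_\mu(A)$ and $f$ vanishes at some time, then $f=O_\mu(\tau A)$ within a distance $\tau$ of that time. This follows by differentiating the transport equation, since $\tau\mu v\le1$.

\medskip
\emph{Step 1. We move the error into disjoint time intervals.} Let $t_i=i\tau$. For $|t-t_i|\le\tau$ solve
$$D\zeta_i^0=-R,\qquad D\zeta_i^{l+1}=-L\zeta_i^l,\qquad\zeta_i^l(\cdot,t_i)=0 .$$
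Then $\zeta_i^l=O_\mu(\tau\de\mu^{-l\ep})$. Fix an integer $M$ with $\mu^{-M\ep}=o(\de^b)$ and put $\zeta_i=\sum_{l\le M}\zeta_i^l$. We have
$$\zeta_i=O_\mu(\tau\de),\qquad D\zeta_i=O_\mu(\de),\qquad\|R+D\zeta_i+L\zeta_i\|=\|L\zeta_i^M\|=o(\de^b).$$
Take a partition of unity $\chi_i(t)$ with $\chi_i=1$ for $|t-t_i|\le\tau/3$, $\chi_i=0$ for $|t-t_i|\ge2\tau/3$ and $|\chi_i^{(j)}|\lesssim\tau^{-j}$. Define
$$\zeta=\sum_i\chi_i\zeta_i,\qquad S=\sum_i\chi_i'\zeta_i,\qquad\bar u=u+\zeta_x,\qquad\bar D=\pa_t+\bar u\pa_x .$$
Since $\zeta_x=O_\mu(\de/v)$, (\ref{new}) and (\ref{small}) show that the error of $\bar u$ is $S+o(\de^b)$. The function $S$ is supported in the middle thirds of the intervals $[t_i,t_{i+1}]$. Using $\de\le v^2$ we get
$$S=O_\mu(\de),\qquad\bar DS=O_\mu(\de/\tau),\qquad\bar u_x=O_\mu(\mu v).$$

\emph{Step 2. We cancel $S$ with a modulated wave.} Consider an interval $[t_i,t_{i+1}]$ on which $S\not\equiv0$. Let $\eta(t)$ be a cutoff supported in its interior, equal to $1$ on its middle third, with $|\eta'|\lesssim1/\tau$. Fix a constant $C_0$ with $4|S|\le C_0\de$ and let $A=\eta\,(C_0\de-2S)^{1/2}$. Then
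\begin{equation}\label{amp}
S+\tfrac12A^2=\tfrac12C_0\de\,\eta(t)^2,\qquad A=O_\mu(\de^{1/2}),\qquad\bar DA=O_\mu(\de^{1/2}/\tau).
\end{equation}
For small $|\sigma|$, lemma \ref{stokes} in the appendix provides a speed $c(\sigma)$ and a real profile $\Psi(\sigma,y)=\sigma\sum_{j\ne0}\Psi_j(\sigma)e^{ijy}$ such that
\begin{equation}\label{wave}
-c\,\Psi_y+\tfrac12\Psi_y^2+L_y\Psi=\tfrac12\sigma^2 .
\end{equation}
We define a phase $\phi$ by
\begin{equation}\label{eik}
\bar D\phi+\kappa^{1+a}c(\kappa^{-a}A)=0,\qquad\kappa=\phi_x,\qquad\phi(x,t_i)=nx .
\end{equation}
To solve this problem, note that $p=\kappa/n$ must satisfy the scalar quasilinear equation
$$\bar Dp+n^a\pa_x\big(p^{1+a}c(p^{-a}n^{-a}A)\big)+\bar u_xp=0,\qquad p(\cdot,t_i)=1 .$$
Here $n^a\le v$, and $n^{-a}A=O_\mu(n^{-a}\de^{1/2})$ is small by (\ref{small}). As long as $1/2\le p\le2$, the derivatives of $p$ and $p_x$ along characteristics are bounded by $Cv\mu$ and $Cv(\mu+|p_x|)^2$ respectively. Since $\tau\mu v=\mu^{-\ep}$, the smooth solution exists on $[t_i,t_{i+1}]$, with $|p_x|\le\mu$ and $|p-1|\lesssim\mu^{-\ep}$. The higher derivatives satisfy linear differential inequalities, which give $p=O_\mu(1)$. The equation then gives $\bar Dp=O_\mu(\mu v)$. The mean of $p$ is conserved, so we recover a solution $\phi$ of (\ref{eik}) with $\phi-nx$ periodic.

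The wave is the periodic function
$$\psi=\kappa^{a-1}\Psi(\kappa^{-a}A,\phi)=\sum_{j\ne0}f_je^{ij\phi},\qquad f_j=\frac A\kappa\,\Psi_j(\kappa^{-a}A).$$
It vanishes near $t_i$ and $t_{i+1}$, and we set $\psi=0$ on the intervals where $S\equiv0$. For every $N$,
$$f_j=O_\mu\big(|j|^{-N}\de^{1/2}/n\big),\qquad\bar Df_j=O_\mu\big(|j|^{-N}\de^{1/2}/(n\tau)\big).$$
With $\Psi$ evaluated at $(\sigma,y)=(\kappa^{-a}A,\phi)$, we obtain
\begin{align*}
\bar D\psi&=-\kappa^{2a}c\,\Psi_y+O\big(\de^{1/2}/(n\tau)\big),\\
\tfrac12\psi_x^2&=\tfrac12\kappa^{2a}\Psi_y^2+O(\de\mu/n),\\
L\psi&=\kappa^{2a}L_y\Psi+O(\de^{1/2}\mu n^{a}/n).
\end{align*}
The first line uses (\ref{eik}). The third follows by applying lemma \ref{wkb} of the appendix to each $f_je^{ij\phi}$, with $|j|n$ in place of $n$ and taking conjugates when $j<0$. The three remainders are $O(\de^{1/2}/(n\tau))$, and by (\ref{wave}) the main terms add up to $A^2/2$. In view of (\ref{new}), (\ref{small}) and (\ref{amp}), after subtracting a function of $t$ the error of $\bar u+\psi_x$ is $o(\de^b)$.

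\medskip
\emph{Step 3. We truncate in frequency.} Let $f=\zeta+\psi$, and let $G$ be given by $\hat G(k)=\rho(2k/\la)\hat f(k)$. The previous bounds imply $\|\pa_x^jf\|+\|\pa_x^jf_t\|\le C_j\la^Cn^j$, with $C$ independent of $j$. Since $n\sim\la^{1-\ep}$, the functions $f-G$ and $(f-G)_t$, and each of their spatial derivatives, are smaller than any power of $1/\la$. By (\ref{new}), the error $R'$ of $u+G_x$ is still $o(\de^b)$. Hence $\|R'\|\le\de^b=\la^{-2\be b}$ for large $\mu$. Furthermore
$$\|G\|\lesssim\tau\de+\de^{1/2}/n\lesssim\tau\de,\qquad\|G_x\|\lesssim\de^{1/2},\qquad\|G_{xx}\|\lesssim n\de^{1/2}=o(\la^{1-\be}).$$
Thus the new pair is of level $\la$. Finally, $\zeta_i=0$ if $R$ vanishes for $|t-t_i|\le\tau$, and this gives the statement about supports. \eop

To prove theorem \ref{t2}, take $\mu_0$ large and $\mu_{q+1}=\mu_q^b$. Let $\tau_q$ and $\de_q$ be the corresponding values of $\tau$ and $\de$. Choose $\chi\in C_c^\infty(I)$ with $0\le\chi\le\max\chi=1$, and apply (\ref{new}) to $(u^*,0)$ with $f=c_0\de_0\chi(t)\sin x$. If the constant $c_0>0$ is small, independently of $\mu_0$, we get a pair $(U_0,R_0)$ of level $\mu_0$ with $U_0=c_0\de_0\chi\cos x$.

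Since $\sum\tau_q\to0$ as $\mu_0\to\infty$, lemma \ref{step} produces pairs $(U_q,R_q)$ of level $\mu_q$, all supported in $I$. By Bernstein's inequality
$$\sup_t\|U_{q+1}-U_q\|_{C^\theta}\lesssim\mu_{q+1}^{\theta-\be}.$$
Hence $U_q$ converges in $C([0,T],C^\theta)$ to a function $U$, whose norm is at most $\ep_0$ if $\mu_0$ is large. As $R_q\to0$ uniformly, $u=u^*+U$ solves (\ref{eq}). The first Fourier coefficient of $U-U_0$ is $O(\sum\tau_q\de_q)=o(\de_0)$, so $U\not\equiv0$.

Testing the equation for $u$ with $u^*$ we find $\frac d{dt}\int uu^*dx=\frac12\int u^*_xU^2dx$. If the energy of $u$ were constant, we would have
$$\frac d{dt}\int_\T U^2dx=-\int_\T u^*_xU^2dx ,$$
and Gronwall's inequality would give $U\equiv0$. This contradiction ends the proof. \eop

\begin{rem}
Take $u^*=0$ and start the solution at a time when its energy is maximal. We obtain a nonzero H\"older continuous solution whose energy never exceeds its initial value, and which vanishes identically after a finite time.
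\end{rem}

\begin{rem}
Every smooth datum has a smooth solution for a short time. Applying theorem \ref{t2} with disjoint intervals $I$, we see that it also has infinitely many solutions of class $C^\theta$.
\end{rem}

\section{The critical exponent for $\al\ge3/2$.}\label{s4}

We now prove that the exponent in theorem \ref{t2} cannot be improved when $\al\ge3/2$. We set $\theta_\al=0$ for $\al\ge2$.

\begin{thm}\label{t3}
Let $\al\ge3/2$ and $\theta_\al<\theta<1$. Then every solution of (\ref{eq}) of class $C^\theta$ has constant energy.
\end{thm}

Proof: Now $a\ge1/2$, and the constants may depend on $u$. Let $F=-\frac12(u^2)_x$, so that
$$u_t+Lu=F,\qquad\|P_Nu\|\lesssim N^{-\theta},\qquad\|P_NF\|\lesssim N^{1-\theta}.$$
Let $g$ be a function with compact support in $0<t<T$, whose frequency we denote by $k_0$. For a symbol $s(k_0,\dots,k_n)$, an integration by parts in time gives
\begin{equation}\label{nf}
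[i\Omega s;g,u,\dots,u]=[s;g_t,u,\dots,u]+\sum_{j=1}^n[s;g,u,\dots,F,\dots,u],\qquad\Omega=\sum_{j=1}^n\omega(k_j),
\end{equation}
where $F$ has frequency $k_j$ in the $j$-th term. For a triple of type $(m,\la)$ with zero sum we have the elementary bound (see \cite[Lemma 2.1]{MV})
\begin{equation}\label{res}
|\omega(k_1)+\omega(k_2)+\omega(k_3)|\sim m\la^a .
\end{equation}

The difficulty in (\ref{nf}) is that $F$ costs almost a full derivative. The next lemma reduces this cost to less than $a$ derivatives. We say that $g$ is \emph{$\mu$-slow}, with $\mu\ge1$, if it is a trigonometric polynomial in $x$ of degree at most $\mu$, with coefficients in $C_c^1(0,T)$, and $\|g\|\le1$, $\|g_t\|\le\mu^\al$. A \emph{multiplier at scale $\la$} is a Fourier multiplier $B$ whose symbol is supported in $|k|\sim\la$ and satisfies $|B^{(j)}(k)|\lesssim\la^{-j}$. We define
$$Z(g,B)=[1;g,BF,u]+[1;g,Bu,F].$$

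\begin{lemma}\label{boot}
There is $r\in(0,a)$ such that, for all $\mu,\la\ge1$, every $\mu$-slow $g$ and every multiplier $B$ at scale $\la$,
\begin{equation}\label{Z}
|Z(g,B)|\lesssim\mu+\la^r .
\end{equation}
\end{lemma}

Proof of lemma \ref{boot}: Only frequencies $\lesssim\mu+\la$ enter in $Z$, so (\ref{Z}) holds with $r=1$. This settles the case $a>1$. Suppose that (\ref{Z}) holds for some $r\in[a,1]$. We shall lower $r$, and for this we may assume $\la\gg\mu$.

Expanding $F$ and symmetrizing, we find
$$Z(g,B)=\frac i6\Big[\rho(k_0/\mu)\sum_{j=1}^3e(k_0,k_j);g,u,u,u\Big],\qquad e(k_0,k)=(k_0+k)\big(B(k)+B(-k_0-k)\big).$$
Let $\mu_1$ be a dyadic number comparable to a large fixed multiple of $\mu$. We decompose each of $k_1,k_2,k_3$ into the part $|k_j|\lesssim\mu_1$ and dyadic parts above $\mu_1$. In a nonzero piece, let $k_1$ be the smallest frequency, at scale $m\ge\mu_1$. The other two have a common size $\nu$. We have $m\lesssim\la\lesssim\nu$, and either $\nu\sim\la$ or $m\sim\la$.

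Since $e(0,\cdot)$ is odd, $e(k_0,k_2)+e(k_0,k_3)$ vanishes for $k_0=k_1=0$. The term $e(k_0,k_1)$ is present only if $m\sim\la$. Therefore the piece is a symbol $s$ of size $m$ in the coordinates $(k_0,k_1,k_2)$, with scales $(\mu,m,\nu)$. By (\ref{mult}), the pieces with $m=\mu_1$ contribute $O(\mu)$, and each of the others contributes $O(m^{1-\theta}\nu^{-2\theta})$.

For $m>\mu_1$ there is a second bound. The presence of $k_0$ changes $\Omega$ by $O(\mu\nu^a)$, so (\ref{res}) gives $|\Omega|\sim m\nu^a$. The derivatives of $\Omega$ satisfy the bounds of a symbol of that size. Hence $\sigma=s/(i\Omega)$ is a symbol of size $\nu^{-a}$, and we apply (\ref{nf}) to it. The term with $g_t$ is $O(\mu m^{-\theta}\nu^{-2\theta})$, because $\mu^\al\nu^{-a}\le\mu$. The term $j=1$ is $O(m^{1-\theta}\nu^{-a})$.

In the terms $j=2,3$ we replace the first $u$ by $\tilde P_mu$ and separate variables:
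\begin{equation}\label{sep}
\sigma=\nu^{-a}\int_{\R^2}\frac{\mu m\,e^{i(y_0k_0+y_1k_1)}}{(1+\mu^2y_0^2)(1+m^2y_1^2)}\,B_y(k_2)\,dy .
\end{equation}
Here the $B_y$ are multipliers at scale $\nu$, uniformly in $y$. The sum of the two terms becomes an integral of
$$Z\big(g(\cdot+y_0)\,\tilde P_mu(\cdot+y_1),B_y\big).$$
The first argument is $Cm^{-\theta}$ times a $Cm$-slow function. By our hypothesis these terms add up to $O(\nu^{-a}m^{-\theta}(m+\nu^r))$.

Combining the two bounds, the contribution of the piece is at most a multiple of
$$\mu m^{-\theta}\nu^{-2\theta}+m^{1-\theta}\nu^{-a}+m^{-\theta}\min\big(m\nu^{-2\theta},\nu^{r-a}\big).$$
We sum over the pieces. The first two terms give $O(\mu+\la^{1-a-\theta})$. The third gives $O(\la^{r-a})$ when $\nu\sim\la$. When $m\sim\la$, put $w=r-a+2\theta>0$ and split the sum at $\nu=\la^{1/w}$. This yields $O(\la^{r'}\log(2\la))$ with $r'=1-\theta-2\theta/w$. Now
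\begin{equation}\label{gain}
r-r'=w+\frac{2\theta}w-(1-a+\theta)\ge2\sqrt{2\theta}-(1-a+\theta)=\al-(\sqrt2-\sqrt\theta)^2=:d ,
\end{equation}
and $d>0$ precisely because $\theta>\theta_\al$. Thus (\ref{Z}) holds with $r$ replaced by
$$\max(1-a-\theta,\ r-a,\ r-d/2).$$
Since $1-a-\theta<a$, after finitely many steps we reach an exponent smaller than $a$. We may increase it to make it positive. \eop

Let us record a consequence. Let $s(k_1,\dots,k_n)$ be a symbol of size $M$ on which the two largest frequencies have size $\nu$ and the third largest has size $m$. Using (\ref{nf}) with $g=\chi(t)$, and (\ref{mult}), we always have
\begin{equation}\label{crude}
|[\Omega s]_\chi|\lesssim M\nu^{1-\theta}.
\end{equation}
Suppose in addition that the coordinates of $s$ are one of the two largest frequencies, with scale $\nu$, and linear combinations of the $n-2$ smaller ones. Then
\begin{equation}\label{fine}
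|[\Omega s]_\chi|\lesssim Mm^{-\theta}(m+\nu^r).
\end{equation}
Indeed, the two terms of (\ref{nf}) in which $F$ has one of the largest frequencies are estimated together. We separate variables as in (\ref{sep}) and apply lemma \ref{boot}, with $g$ equal to $\chi$ times a product of translates of the remaining factors. The other terms are $O(Mm^{1-\theta})$.

\begin{lemma}\label{piece}
There is $\ep>0$ such that every piece $s$ of $s_N$ of type $(m,\la)$ satisfies $|[s]_\chi|\lesssim\la^{-\ep}$, uniformly in $N$.
\end{lemma}

Proof of lemma \ref{piece}: By (\ref{res}), $s/\Omega$ is a symbol of size $\la^{-a}$. If $m\le\la^r$, then (\ref{fine}) gives $|[s]_\chi|\lesssim\la^{r-a}$. From now on $m>\la^r$.

Let $\sigma$ be the average of $s/\Omega$ over the permutations of $k_1,k_2,k_3$. It is symmetric and even, and $[s]_\chi=[\Omega\sigma]_\chi$. By (\ref{nf}), this is $O(\la^{-a})$ plus a constant multiple of the quartic expression $[p\,\sigma(k_1,k_2,p)]_\chi$, where $p=k_3+k_4$. Exchanging the pairs $(k_1,k_2)$ and $(k_3,k_4)$, we are left with $[Q]_\chi$, where
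$$Q=p\,\big(\sigma(k_1,k_2,p)-\sigma(k_3,k_4,-p)\big).$$
We shall divide $Q$ by the resonance function of the four frequencies. Define
$$S(p,z)=\sigma(pz,p(1-z),-p),\qquad h(z)=\omega(z)+\omega(1-z)-1 .$$
With $z_1=-k_1/p$ and $z_3=k_3/p$, the evenness of $\sigma$ gives
$$Q=p\,\big(S(p,z_1)-S(p,z_3)\big),\qquad\Omega=\omega(p)\big(h(z_3)-h(z_1)\big).$$

We claim that $S(p,z)=\Sigma(p,h(z))$, where $\Sigma$ is smooth for $p\ne0$, $h\ge h(1/2)$, and
\begin{equation}\label{Sig}
|(p\pa_p)^i(h\pa_h)^j\Sigma|\lesssim\la^{-a},\qquad\Sigma=0\quad\text{unless}\quad|h|\sim h_0:=m\la^a/|\omega(p)| .
\end{equation}
Both $S$ and $h$ are invariant under $z\mapsto1-z$, and $h'(z)=\al(|z|^a-|1-z|^a)<0$ for $z<1/2$. Hence $\Sigma$ is well defined, and its support is given by (\ref{res}). In a region $|1-z|\gtrsim\max(1,|z|)$ the frequency $p(1-z)$ is comparable to the largest of the three. There we have
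\begin{equation}\label{logd}
|(p\pa_p)^i(z\pa_z)^jS|\lesssim\la^{-a},\qquad|(z\pa_z)^jh|\lesssim|h|\sim|z|(1+|z|)^{a-1}.
\end{equation}
For $z\le1/4$ also $|zh'|\sim|h|$, and (\ref{Sig}) follows from the chain rule. For $|z-1/2|\le1/4$, both $S$ and $h$ are even in $z-1/2$. They are thus smooth functions of $(z-1/2)^2$, with uniform bounds. The derivative of $h$ in this variable does not vanish, since $h''(1/2)>0$. This proves the claim.

Consequently $Q=\Omega\,\Theta$, with
$$\Theta=-\frac p{\omega(p)}\;\frac{\Sigma(p,h_1)-\Sigma(p,h_3)}{h_1-h_3},\qquad h_j=h(z_j).$$
This divided difference vanishes unless $|h_1|$ or $|h_3|$ is comparable to $h_0$. Together with its derivatives under $p\pa_p$, $h_1\pa_{h_1}$ and $h_3\pa_{h_3}$, it is $O(\la^{-a}/\max(|h_1|,|h_3|))$. If the maximum is much larger than $h_0$, this is clear from the quotient. Otherwise it follows by writing the quotient as the average of $\pa_h\Sigma$ between $h_1$ and $h_3$.

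Decompose $\Theta$ dyadically in $k_1,\dots,k_4$ and $p$. By symmetry we may assume that $k_1$ and $k_3$ have the smaller dyadic size in their pairs, and that $(k_1,k_2,p)$ is of type $(m,\la)$. Then $|k_2|\sim\max(|p|,|k_1|)$ and $|k_4|\sim\max(|p|,|k_3|)$, so (\ref{logd}) applies at $z_1$ and $z_3$. Let $(m',\la')$ be the type of $(k_3,k_4,-p)$. In the coordinates $(p,k_1,k_3)$, each with its own size as scale, the piece of $\Theta$ is a symbol of size
$$M=\frac{|p|\,\la^{-a}}{\max(m\la^a,\,m'\la'^a)} .$$
There are three cases.

(i) $\la'\gg\la$. Then $m'\sim|p|$ and $M\lesssim(\la\la')^{-a}$. The largest frequencies are $k_3,k_4$, the third has size $\la$, and $p=-k_1-k_2$. By (\ref{fine}) these pieces contribute to $[Q]_\chi$ at most a multiple of
$$\sum_{\la'\gg\la}(\la\la')^{-a}\la^{-\theta}(\la+\la'^r)\lesssim\la^{1-2a-\theta}+\la^{r-2a-\theta}\lesssim\la^{-\theta}.$$

(ii) $\la'\lesssim\la$ and $|p|\sim m$. Then $M\lesssim\la^{-2a}$, and (\ref{crude}) gives $O(\la^{1-2a-\theta})=O(\la^{-\theta})$.

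(iii) $\la'\lesssim\la$ and $|p|\sim\la$. Then $|k_2|\sim|k_4|\sim\la$, $|k_1|\sim m$ and $|k_3|\sim m'$, and we may use $k_2$ as a coordinate in place of $p$. With $m''=\max(m,m')>\la^r$ we have $M\sim\la^{1-2a}/m''$. By (\ref{fine}) the contribution is at most a multiple of
$$\la^{1-2a}(m'')^{-1-\theta}(m''+\la^r)\lesssim\la^{-r\theta}.$$

Cases (ii) and (iii) contain $O(\log^2(2\la))$ pieces, and the lemma follows. \eop

Finally, (\ref{flux}) and lemma \ref{piece} give
$$\Big|\int_0^T\chi'E_N\,dt\Big|\lesssim\sum_{\la\gtrsim N}\la^{-\ep}\log(2\la).$$
The right-hand side tends to zero as $N\to\infty$, and theorem \ref{t3} is proved. \eop

\section{Appendix}

We prove here the two lemmas used in Step 2 of lemma \ref{step}. The first is the classical construction of Stokes waves of small amplitude.

\begin{lemma}\label{stokes}
Let $\al>0$, $\al\ne1$. For $|\sigma|\le\sigma_0$, with $\sigma_0>0$ small, there are smooth real functions $c(\sigma)$ and $\Psi(\sigma,y)=\sigma\sum_{j\ne0}\Psi_j(\sigma)e^{ijy}$ which satisfy (\ref{wave}), with $|\pa_\sigma^l\Psi_j|\le C_le^{-|j|}$ for all $l\ge0$.
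\end{lemma}

Proof: We work in the Banach algebra of the series $\sum_{j\ge0}f_j\cos jy$ with $\sum e^j|f_j|<\infty$. Let $\Pi$ be the projection on the modes $j\ge2$, and let $\pi_1$ give the coefficient of $\cos y$. We look for $\Psi_y=s(\cos y+f)$ with $f=\Pi f$. Since $L\Psi=\Lambda^a\Psi_y$, the left-hand side of (\ref{wave}) is constant provided that
$$c=1+\frac s2\,\pi_1\big((\cos y+f)^2\big),\qquad f=-\frac s2\,(\Lambda^a-c)^{-1}\Pi\big((\cos y+f)^2\big).$$
As $\inf_{j\ge2}|j^a-1|>0$, the operator $(\Lambda^a-c)^{-1}\Pi$ is bounded and depends smoothly on $c$ near $1$. The implicit function theorem at $(s,c,f)=(0,1,0)$ gives a smooth curve of solutions. Averaging in $y$, we see that the constant is $\sigma^2/2$ with
$$\sigma=s\Big(\frac1{2\pi}\int_\T(\cos y+f)^2dy\Big)^{1/2},$$
and $s\mapsto\sigma$ is a smooth change of parameter near $0$. \eop

\begin{lemma}\label{wkb}
Fix $b'>1$ and let $n\ge\mu^{b'}$ be an integer. Suppose that $f$ and $\phi-nx$ are periodic, $f=O_\mu(1)$, $\phi_x=O_\mu(n)$ and $n/2\le\phi_x\le2n$. Then
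$$\|L(fe^{i\phi})-i\omega(\phi_x)fe^{i\phi}\|\lesssim\mu n^a .$$
\end{lemma}

Proof: For $k\notin[n/4,4n]$ we have $|\phi_x-k|\gtrsim n+|k|$. Repeated integration by parts shows that the $k$-th Fourier coefficient of $fe^{i\phi}$ is then $O\big((\mu/(n+|k|))^N\big)$ for every $N$. Up to an error smaller than any power of $1/n$, we may therefore replace $\omega(k)$ by $\omega(k)\tilde\varphi(k/n)$, where $\tilde\varphi\in C_c^\infty(0,\infty)$ equals $1$ on $[1/4,4]$. The resulting operator is the convolution on $\R$ with a kernel $K$ such that
$$\int_\R K(y)e^{-i\phi_x(x)y}dy=i\omega(\phi_x(x)),\qquad\int_\R|y|^j|K(y)|dy\lesssim n^{1+a-j}.$$
The estimate follows by integrating against $K$ the expansion
$$f(x-y)e^{i\phi(x-y)}=f(x)e^{i\phi(x)}e^{-i\phi_x(x)y}+O(\mu|y|+n\mu y^2).$$
\eop

\end{document}
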